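\documentclass[11pt,letterpaper,oneside,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{The number of rational points near a curved hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the rational points with denominator at most $Q$ lying within $\delta/Q$ of a hypersurface in $\R^n$ with non-vanishing Gaussian curvature. For $n\geq 4$ the error term is $O(Q^{n-1})$, which is best possible and removes the logarithmic loss in a theorem of Huang. For curves and surfaces we obtain the optimal upper bounds, and an asymptotic formula in the optimal range of $\delta$. We deduce the Robert--Sargos inequality without the $\varepsilon$. The proof replaces the usual iteration of Poisson summation by a single positivity argument.
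\end{abstract}

\maketitle

\section{Introduction}
Counting rational points near a manifold is the central step in the metric theory of simultaneous Diophantine approximation (see \cite{Ber,BDV,VV}). When the distance shrinks to zero, it becomes a smooth analogue of the question of Serre \cite{Serre} whether a non-linear irreducible projective variety of dimension $d$ has $O(Q^d(\log Q)^c)$ rational points of height at most $Q$.

We work in the following setting. Let $n\geq 2$ and $d=n-1$. Let $U\subset\R^d$ be open and connected, and let $f:U\to\R$ be of class $C^3$ with
\[
\det\nabla^2 f(x)\neq 0\qquad (x\in U).
\]
Locally, every hypersurface in $\R^n$ with non-vanishing Gaussian curvature is the graph of such a function. Fix a non-negative $w\in C_c^\infty(U)$, not identically zero. For an integer $Q\geq 3$ and $0\leq\delta<1/2$, put
\[
N(Q,\delta):=\sum_{1\leq q\leq Q}\ \sum_{\substack{a\in\Z^d\\ \|qf(a/q)\|\leq\delta}}w\left(\frac aq\right),
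\]
where $\|\cdot\|$ is the distance to the nearest integer. This is a weighted count of the points $(a/q,b/q)$ at vertical distance at most $\delta/q$ from the graph of $f$. Its expected value is
\[
N_0(Q,\delta):=\frac{2\delta Q^n}{n}\int_{\R^d}w(x)\,dx .
\]

For planar curves, Huxley \cite{Huxley} proved $N(Q,\delta)\ll\delta^{1-\varepsilon}Q^2+Q\log Q$, and Vaughan--Velani \cite{VV} proved $N(Q,\delta)\ll\delta Q^2+Q^{1+\varepsilon}$. Huang \cite{Huang1} gave an asymptotic formula with error $O(\delta^{1/2}\log(1/\delta)Q^{3/2}+Q^{1+\varepsilon})$. The lower bound $N(Q,\delta)\gg\delta Q^n$ is known once $\delta Q$ exceeds a constant, by Beresnevich--Dickinson--Velani \cite{BDV} for curves and by Beresnevich \cite{Ber} for analytic hypersurfaces. In higher dimensions, Huang \cite{Huang2} showed that
\[
N(Q,\delta)-N_0(Q,\delta)\ll
\begin{cases}
Q^2\exp(c\sqrt{\log Q}), & n=3,\\
Q^{n-1}(\log Q)^c, & n\geq 4,
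\end{cases}
\]
for some constant $c$, assuming a number of derivatives that grows with $n$. Schindler--Yamagishi \cite{SY} extended his method to higher codimension, with losses of the same kind. We prove the following.

\begin{thm}\label{main-thm}
If $f\in C^4(U)$, then
\[
N(Q,\delta)=N_0(Q,\delta)+O(E),
\]
where
\[
E=\begin{cases}
Q^{n-1}, & n\geq 4,\\
Q^2\log(2+\delta Q), & n=3,\ \det\nabla^2f>0,\\
Q^2(\log Q)\log(2+\delta Q/\log Q), & n=3,\ \det\nabla^2f<0,\\
Q(1+\delta Q)^{1/2}\log\bigl(2Q/(1+\delta Q)\bigr), & n=2.
\end{cases}
\]
If $f$ is only of class $C^3$, the same holds with the error $O(E+\delta^{1/2}Q^{n-1/2})$. The implied constants depend only on $f$ and $w$.
\end{thm}

\begin{cor}\label{cor-upper}
If $f\in C^3(U)$, then
\[
N(Q,\delta)\ll\delta Q^n+
\begin{cases}
Q^{n-1}, & n\geq 4,\text{ or }n=3\text{ and }\det\nabla^2f>0,\\
Q^2\log Q, & n=3\text{ and }\det\nabla^2f<0,\\
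(1+\delta Q)^{1/2}Q\log Q, & n=2.
\end{cases}
\]
In these three cases, $N(Q,\delta)\sim N_0(Q,\delta)$ as soon as $\delta Q$, $\delta Q/\log Q$ and $\delta Q/(\log Q)^2$, respectively, tend to infinity.
\end{cor}

Quadrics show that the error term for $n\geq4$ cannot be improved. The same is true of the logarithms and of the three ranges of $\delta$ in Corollary \ref{cor-upper}.

\begin{prop}\label{prop-sharp}
Let $Q$ be sufficiently large.
\begin{enumerate}
\item If $f$ is a non-singular quadratic form with integer coefficients, then $|N(Q,\delta)-N_0(Q,\delta)|\gg Q^{n-1}$ for at least one of $\delta=1/(4Q)$ and $\delta=1/(2Q)$.
\item If $f(x_1,x_2)=x_1x_2$, then $N(Q,\delta)\gg Q^2\log Q$.
\item If $f(x)=x^2$, then $N(Q,\delta)\gg(1+\delta Q)^{1/2}Q\log Q$.
\end{enumerate}
\end{prop}

Robert--Sargos \cite{RS} proved the next statement with the bound $\Delta M^{4+\varepsilon}+M^{2+\varepsilon}$. The case $\alpha=2$ shows that the logarithm is needed in general.

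\begin{cor}\label{cor-RS}
Let $\alpha\in\R\setminus\{0,1\}$, let $M\geq2$ be an integer and let $\Delta\geq0$. The number of integer solutions of
\[
|m_1^\alpha+m_2^\alpha-m_3^\alpha-m_4^\alpha|\leq\Delta M^\alpha,\qquad M<m_1,\dots,m_4\leq 2M,
\]
is $\ll_\alpha\Delta M^4+M^2\log M$.
\end{cor}

We now describe the main point of the proof. Let $\sigma$ be the signature of $\nabla^2f$, that is, the number of positive eigenvalues minus the number of negative ones. The counting problem is governed by the sums
\begin{equation}\label{def-theta}
\theta(q,j):=q^{-d/2}\sum_{a\in\Z^d}w\left(\frac aq\right)e\left(jqf\left(\frac aq\right)\right).
\end{equation}
Poisson summation gives $\theta(q,j)\approx e(\sigma/8)\overline{\theta^*(j,q)}$, where $\theta^*$ is formed in the same way from the Legendre transform of $f$. This duality is the basis of \cite{Huang1,Huang2}, and the dual curve already appears in \cite{Huxley}. When $\delta=1/Q$, both $q$ and $j$ run up to $Q$, so the dual problem is exactly as large as the original one. In \cite{Huang2} one passes back and forth between the two problems, losing a factor at each step. A similar loss occurs in the quadratic large sieve of Heath-Brown \cite{HB}. Li \cite{Li} removed it for Hecke eigenvalues, by an induction combining positivity with Poisson summation.

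We use the duality only once at this scale, and sum $\theta+\theta^*$ against the kernel
\[
K(q,j)=e^{-(q+|j|)/Q}(q\pm ij)^{-\kappa}.
\]
For a suitable sign and a suitable $\kappa\in[0,2]$, the kernel is odd under the duality, so the terms with $j\neq0$ from the two hypersurfaces cancel. It is also positive definite in $j$, so both sums count points with non-negative weights. Each count is therefore bounded by the terms with $j=0$. A logarithm appears precisely when $\kappa=d/2+1$.

Imposing sign conditions on a test function in a summation formula is the principle behind linear programming bounds; see \cite{CE}, and \cite{CG} for the use of $-1$ eigenfunctions. For quadratic forms, upper bounds at the critical scale were obtained by Eskin--Margulis--Mozes \cite{EMM} through homogeneous dynamics. Their exceptional signatures $(2,1)$ and $(2,2)$ correspond to our two logarithmic cases.

Section \ref{sec2} contains preliminary lemmas, and Section \ref{sec3} proves the duality for functions with three or four derivatives. The positivity argument is carried out in Section \ref{sec4}. In Section \ref{sec5} we use it to bound the non-zero frequencies for general $\delta$. All the results above are then deduced in Section \ref{sec6}.

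We write $e(x)=e^{2\pi ix}$, and $|\cdot|$ denotes the Euclidean norm of a vector or the operator norm of a matrix. We always assume $f\in C^r(U)$ with $r\in\{3,4\}$, and implied constants may depend on $f$ and $w$. For $X\geq1$ we set
\[
\ell(X):=\begin{cases}\log 2X, & \text{if } d=1,\text{ or if } d=2\text{ and }\sigma=0,\\ 1, & \text{otherwise.}\end{cases}
\]

\section{Lemmas}\label{sec2}
We begin with the Selberg polynomials.

\begin{lem}\label{lem:Selberg}
Let $0\leq\delta<1/2$ and $J>0$. There are real trigonometric polynomials $S^\pm(y)=\sum_{|j|\leq J}s_j^\pm e(jy)$ such that
\[
S^-(y)\leq\mathbf 1_{\|y\|\leq\delta}\leq S^+(y),\qquad |s_0^\pm-2\delta|\leq\frac1J,
\]
and $s_j^\pm\ll\min(\delta+1/J,\,1/|j|)$ for $1\leq|j|\leq J$.
\end{lem}

For $J\geq1$ this is the construction in \cite[Chapter 1]{Mont} with degree $\lfloor J\rfloor$. For $J<1$ one takes the constants $2\delta\pm1$.

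Let $A$ be a non-singular real symmetric $d\times d$ matrix. We call a real function $g\in C^2(\R^d)$ \emph{admissible} if
\[
|\nabla^2g(x)-A|\leq\frac{1}{2|A^{-1}|}\qquad(x\in\R^d).
\]
Admissible functions form a convex set. If $g$ is admissible, then $\nabla^2g(x)$ has the signature of $A$, and both it and its inverse are bounded in terms of $A$. Moreover, $x\mapsto x-A^{-1}\nabla g(x)$ has Lipschitz constant at most $1/2$. Hence $\nabla g$ is a bijection of $\R^d$, and
\begin{equation}\label{eq:bilip}
|\nabla g(x)-\nabla g(x')|\asymp|x-x'|.
\end{equation}

Fix a real $\phi\in C_c^\infty(\R^d)$ with $\int\phi=1$ and $\int y^\beta\phi(y)\,dy=0$ for all multi-indices with $1\leq|\beta|\leq3$.

\begin{lem}\label{lem:local}
In proving Theorem \ref{main-thm} we may assume that $U=\R^d$, that the derivatives of $f$ of orders $3,\dots,r$ are bounded, and that for some $A$ as above
\begin{equation}\label{eq:H}
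|\nabla^2f(x)-A|\int_{\R^d}|\phi|\leq\frac1{2|A^{-1}|}\qquad(x\in\R^d).
\end{equation}
\end{lem}

\begin{proof}
Let $x_0\in U$, let $P$ be the Taylor polynomial of $f$ of degree two at $x_0$, and let $A=\nabla^2f(x_0)$. Take $\chi\in C_c^\infty(\R^d)$ equal to $1$ near the origin. For small $\rho>0$, the function
\[
P(x)+\chi\left(\frac{x-x_0}{\rho}\right)\bigl(f(x)-P(x)\bigr)
\]
lies in $C^r(\R^d)$. It equals $f$ near $x_0$, equals $P$ outside a compact set, and has Hessian $A+O(\rho)$. It therefore has the required properties if $\rho$ is small enough. Since $N$ and $N_0$ are linear in $w$, the lemma follows by a smooth partition of unity on the support of $w$.
\end{proof}

We keep these assumptions until the end of the proof of Theorem \ref{main-thm}. In particular, $f$ is admissible. We need a form of the stationary phase formula that allows the higher derivatives of the phase to be large. The proof is the usual deformation to a quadratic phase (compare \cite[Section 7.7]{Hor}).

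\begin{lem}\label{lem:SP}
Let $\lambda\geq1$, and let $g\in C^\infty(\R^d)$ be admissible with
\begin{equation}\label{eq:derivs}
\partial^\beta g\ll_\beta\lambda^{(|\beta|-3)/2}\qquad(|\beta|\geq3).
\end{equation}
Let $z\in\R^d$ and $\xi=\nabla g(z)$. Then
\[
\lambda^{d/2}\int_{\R^d}w(x)e\bigl(\lambda(g(x)-\xi\cdot x)\bigr)\,dx
=e\left(\frac\sigma8\right)\frac{w(z)\,e\bigl(\lambda(g(z)-\xi\cdot z)\bigr)}{|\det\nabla^2g(z)|^{1/2}}
+O\left(\frac{\lambda^{-1/2}}{(1+|z|)^{d+1}}\right).
\]
\end{lem}

\begin{proof}
Put $x=z+u/\sqrt\lambda$, $W(u)=w(x)$ and $B=\nabla^2g(z)$. Set
\[
\varphi_0(u)=\tfrac12\,u\cdot Bu,\qquad
\varphi_1(u)=\lambda\bigl(g(x)-g(z)-\xi\cdot(x-z)\bigr),\qquad
\varphi_s=(1-s)\varphi_0+s\varphi_1,
\]
and $I(s)=\int W(u)e(\varphi_s(u))\,du$ for $0\leq s\leq1$. The left side in the lemma equals $e(\lambda(g(z)-\xi\cdot z))I(1)$.

The function $\varphi_1-\varphi_0$ vanishes at $0$ together with its derivatives of order at most two. By \eqref{eq:derivs}, its higher derivatives are $O(\lambda^{-1/2})$. Thus, for every $\beta$,
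\[
\partial^\beta(\varphi_1-\varphi_0)(u)\ll_\beta\lambda^{-1/2}(1+|u|)^3.
\]
Each $\varphi_s$ is admissible with $\nabla\varphi_s(0)=0$, so $|\nabla\varphi_s(u)|\asymp|u|$ by \eqref{eq:bilip}. Its derivatives of order at least two are bounded, as are all derivatives of $W$. The operator
\[
\mathcal D=\frac1{1+|\nabla\varphi_s|^2}\left(1+\frac1{2\pi i}\nabla\varphi_s\cdot\nabla\right)
\]
fixes $e(\varphi_s)$, and its coefficients and all their derivatives are $O((1+|u|)^{-1})$. On the support of $W$ the point $z+u/\sqrt\lambda$ is bounded, so that $1+|u|\gg1+|z|$ there. Integrating by parts $2d+5$ times with $\mathcal D$, we get
\[
I'(s)=2\pi i\int W(\varphi_1-\varphi_0)e(\varphi_s)\,du
\ll\lambda^{-1/2}\int_{\operatorname{supp}W}\frac{du}{(1+|u|)^{2d+2}}
\ll\frac{\lambda^{-1/2}}{(1+|z|)^{d+1}}.
\]

It remains to compute $I(0)$. Fourier inversion and the Fresnel integral give
\[
I(0)=\frac{e(\sigma/8)}{|\det B|^{1/2}}\int_{\R^d}\widehat w(v)\,e\left(-\frac{v\cdot B^{-1}v}{2\lambda}\right)e(z\cdot v)\,dv.
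\]
The functions $\lambda\widehat w(v)\bigl(e(-v\cdot B^{-1}v/(2\lambda))-1\bigr)$ lie in a bounded subset of the Schwartz space. Hence the last integral is $w(z)+O(\lambda^{-1}(1+|z|)^{-d-1})$, and the lemma follows.
\end{proof}

\section{Transform the exponential sums}\label{sec3}
For $\xi=\nabla f(z)$, define
\[
f^*(\xi):=\xi\cdot z-f(z),\qquad w^*(\xi):=w(z)\,|\det\nabla^2f(z)|^{-1/2}.
\]
The weight $w^*$ is non-negative, bounded and compactly supported. Let $\theta^*(q,j)$ be given by \eqref{def-theta} with $(f^*,w^*)$ in place of $(f,w)$. Trivially, for $q\geq1$ and $j\in\Z$,
\begin{equation}\label{eq:trivial}
\theta(q,j)\ll q^{d/2},\qquad\theta^*(q,j)\ll q^{d/2}.
\end{equation}

\begin{lem}\label{lem:dual}
For all integers $q,j\geq1$,
\[
\theta(q,j)=e\left(\frac\sigma8\right)\overline{\theta^*(j,q)}+O\left(q^{d/2}(qj)^{1-r/2}+j^{d/2}(qj)^{-1/2}\right).
\]
\end{lem}

\begin{proof}
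Put $\lambda=qj$ and
\[
g(x):=\int_{\R^d}f\left(x-\frac y{\sqrt\lambda}\right)\phi(y)\,dy.
\]
This function is smooth, and it is admissible by \eqref{eq:H}. Placing three derivatives on $f$ and the others on $\phi$ gives \eqref{eq:derivs}. By Taylor's theorem and the vanishing of the moments of $\phi$,
\begin{equation}\label{eq:approx}
g-f\ll\lambda^{-r/2},\qquad\nabla g-\nabla f\ll\lambda^{-1},\qquad\nabla^2g-\nabla^2f\ll\lambda^{-1/2}.
\end{equation}
We replace $f$ by $g$ in \eqref{def-theta} and apply Poisson summation, obtaining
\begin{equation}\label{eq:poisson}
\theta(q,j)=q^{d/2}\sum_{k\in\Z^d}\int_{\R^d}w(x)\,e\left(\lambda\Bigl(g(x)-\frac kj\cdot x\Bigr)\right)dx+O\left(q^{d/2}\lambda^{1-r/2}\right).
\end{equation}

Let $\xi=k/j$, and define $z,z'$ by $\nabla g(z)=\nabla f(z')=\xi$. By \eqref{eq:bilip} and \eqref{eq:approx}, we have $|z-z'|\ll\lambda^{-1}$ and $1+|z|\asymp1+|z'|\asymp1+|\xi|$. Since $z$ is a critical point of $g(x)-\xi\cdot x$,
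\[
g(z)-\xi\cdot z=g(z')-\xi\cdot z'+O(\lambda^{-2})=-f^*(\xi)+O(\lambda^{-3/2}).
\]
Also $w(z)|\det\nabla^2g(z)|^{-1/2}$ and $w^*(\xi)$ differ by $O(\lambda^{-1/2})$, and both vanish unless $|\xi|\ll1$. By Lemma \ref{lem:SP}, the integral in \eqref{eq:poisson} is therefore
\[
\lambda^{-d/2}\left(e\left(\frac\sigma8\right)w^*(\xi)\,e\bigl(-\lambda f^*(\xi)\bigr)+O\left(\frac{\lambda^{-1/2}}{(1+|\xi|)^{d+1}}\right)\right).
\]
The lemma follows, because $q^{d/2}\lambda^{-d/2}=j^{-d/2}$ and $\sum_k(1+|k|/j)^{-d-1}\ll j^d$.
\end{proof}

\section{Count points at the critical distance}\label{sec4}
For $X\geq1$, let
\[
C(X):=\sum_{q\leq X}\sum_{a\in\Z^d}\frac{w(a/q)}{\bigl(1+X\|qf(a/q)\|\bigr)^2},
\]
and let $C^*(X)$ be the same sum for $(f^*,w^*)$.

\begin{prop}\label{prop:key}
For $X\geq1$, we have $C(X)+C^*(X)\ll X^d\ell(X)$.
\end{prop}

\begin{proof}
Let $m$ be the integer with $m\equiv\sigma+4\pmod 8$ and $-3\leq m\leq4$. Write $m=2\epsilon\kappa$ with $\epsilon=\pm1$ and $0\leq\kappa\leq2$. Then
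\begin{equation}\label{eq:kappa}
e(\sigma/8)=-e(\epsilon\kappa/4).
\end{equation}
If $d=1$, then $\kappa=3/2$. If $d=2$, then $\kappa=2$ for $\sigma=0$ and $\kappa=1$ for $\sigma=\pm2$. Thus $\kappa\leq d/2+1$ for every $d$, with equality exactly in the two cases where $\ell(X)=\log2X$. Consequently
\begin{equation}\label{eq:Z}
Z:=\sum_{h=1}^\infty h^{d/2-\kappa}e^{-h/X}\ll X^{d/2+1-\kappa}\ell(X).
\end{equation}
For $q\geq1$ and $j\in\Z$, define
\[
K(q,j):=e^{-(q+|j|)/X}(q+i\epsilon j)^{-\kappa},
\]
using the principal branch, and put
\[
\Sigma:=\sum_{q=1}^\infty\sum_{j\in\Z}K(q,j)\theta(q,j),\qquad
\Sigma^*:=\sum_{q=1}^\infty\sum_{j\in\Z}K(q,j)\theta^*(q,j).
\]
Both series converge absolutely by \eqref{eq:trivial}.

We first bound $\Sigma+\Sigma^*$ from above. Replacing $j$ by $-j$ conjugates each summand, and the terms with $j=0$ contribute $O(Z)$ by \eqref{eq:trivial}. Hence
\begin{equation}\label{eq:split}
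\Sigma+\Sigma^*=2\Re\sum_{q,j\geq1}\left(K(q,j)\theta(q,j)+\overline{K(j,q)}\ \overline{\theta^*(j,q)}\right)+O(Z).
\end{equation}
For $q,j\geq1$, the numbers $q+i\epsilon j$ and $j+i\epsilon q$ have the same modulus, and their arguments add up to $\epsilon\pi/2$. Together with \eqref{eq:kappa}, this gives
\[
\overline{K(j,q)}=e(\epsilon\kappa/4)K(q,j)=-e(\sigma/8)K(q,j).
\]
By Lemma \ref{lem:dual}, the summand in \eqref{eq:split} is therefore
\[
K(q,j)\left(\theta(q,j)-e(\sigma/8)\overline{\theta^*(j,q)}\right)\ll e^{-(q+j)/X}(q+j)^{d/2-\kappa}(qj)^{-1/2}.
\]
Since $\sum_{q+j=h}(qj)^{-1/2}\ll1$ for every $h$, we conclude that
\begin{equation}\label{eq:upper}
\Sigma+\Sigma^*\ll Z.
\end{equation}

We next bound $\Sigma$ from below. By \eqref{def-theta},
\begin{equation}\label{eq:physical}
\Sigma=\sum_{q=1}^\infty\frac{e^{-q/X}}{q^{d/2}}\sum_{a\in\Z^d}w\left(\frac aq\right)T_q\left(qf\left(\frac aq\right)\right),
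\qquad T_q(y):=\sum_{j\in\Z}\frac{e^{-|j|/X}e(jy)}{(q+i\epsilon j)^\kappa}.
\end{equation}
With $\varrho=e^{-1/X}$, the Poisson kernel satisfies
\[
P(y):=\sum_{j\in\Z}\varrho^{|j|}e(jy)=\frac{1-\varrho^2}{(1-\varrho)^2+4\varrho\sin^2\pi y}\asymp\frac X{(1+X\|y\|)^2}.
\]
If $\kappa=0$, then $T_q=P$. If $\kappa>0$, the gamma integral for $(q+i\epsilon j)^{-\kappa}$ gives
\[
T_q(y)=\frac1{\Gamma(\kappa)}\int_0^\infty t^{\kappa-1}e^{-qt}P\left(y-\frac{\epsilon t}{2\pi}\right)dt.
\]
In either case $T_q(y)>0$ for all $q$ and $y$. Keeping only the range $0<t\leq1/X$ when $\kappa>0$, we also see that
\[
T_q(y)\gg\frac{X^{1-\kappa}}{(1+X\|y\|)^2}\qquad(q\leq X).
\]
By positivity we may discard the terms with $q>X$ in \eqref{eq:physical}, so that
\[
\Sigma\gg X^{1-\kappa-d/2}\,C(X).
\]
Since $w^*\geq0$, the same argument gives $\Sigma^*\gg X^{1-\kappa-d/2}C^*(X)$. Comparing these bounds with \eqref{eq:Z} and \eqref{eq:upper} proves the proposition.
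\end{proof}

\section{Bound the non-zero frequencies}\label{sec5}
A sharp cutoff in $q$ would cost a logarithm, so we decompose it smoothly. Fix a smooth $G\geq0$ supported in $[1/2,2]$ with $\sum_{\nu\in\Z}G(x/2^\nu)=1$ for $x>0$. Let
\[
\psi_\nu(x):=G\left(\frac{2^{-\nu}x}{Q+1-x}\right)\qquad(0<x<Q+1),
\]
and $\psi_\nu(x):=0$ otherwise. We only consider those $\nu$ with $2^{|\nu|}\leq2Q$, as the other $\psi_\nu$ vanish on $\Z$. For $q\in\Z$ we then have
\begin{equation}\label{eq:partition}
\sum_\nu\psi_\nu(q)=\mathbf 1_{1\leq q\leq Q}.
\end{equation}
Let $L:=\ell(Q)$ if $d=2$, and $L:=1$ otherwise. For a given $\nu$, write
\[
R:=2^{|\nu|},\qquad H:=\frac QR\geq\frac12,\qquad J:=\frac Q{LR^{3/4}}.
\]
The function $\psi_\nu$ is supported in an interval of length $O(H)$ on which $\min(x,Q+1-x)\asymp H$, and $\psi_\nu^{(i)}\ll H^{-i}$ for $0\leq i\leq2$. Define
\[
B_\nu(j):=\sum_{q=1}^\infty\psi_\nu(q)q^{d/2}\theta(q,j).
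\]

\begin{lem}\label{lem:off}
For $1\leq Y\leq2J$,
\[
\sum_{Y/2<j\leq Y}|B_\nu(j)|\ll R^{-1/2}Q^{d/2+1}Y^{d/2}\ell(Y)+R^{-1}Q^d(QY)^{2-r/2}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:dual}, for $j\geq1$,
\begin{align}
B_\nu(j)={}&e\left(\frac\sigma8\right)j^{-d/2}\sum_{k\in\Z^d}w^*\left(\frac kj\right)\sum_{q=1}^\infty\psi_\nu(q)q^{d/2}e\left(-qjf^*\left(\frac kj\right)\right)\nonumber\\
&+O\left(HQ^d(Qj)^{1-r/2}+H(Qj)^{(d-1)/2}\right).\label{eq:B}
\end{align}
Summed over $Y/2<j\leq Y$, the error terms contribute
\[
\ll R^{-1}Q^d(QY)^{2-r/2}+R^{-1}(QY)^{(d+1)/2},
\]
which is acceptable since $Y\leq2Q$.

The second derivative of $\psi_\nu(x)x^{d/2}$ is $O(Q^{d/2}H^{-2})$. The trivial bound and two summations by parts give
\[
\sum_{q=1}^\infty\psi_\nu(q)q^{d/2}e(-qy)\ll\frac{Q^{d/2}H}{(1+H\|y\|)^2}
\leq\frac{Q^{d/2}H(1+Y/H)^2}{(1+Y\|y\|)^2}
\ll\frac{R^{-1/2}Q^{d/2+1}}{(1+Y\|y\|)^2},
\]
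where the last step uses $Y/H\leq2R^{1/4}$. Thus the first line of \eqref{eq:B} contributes
\[
\ll R^{-1/2}Q^{d/2+1}Y^{-d/2}C^*(Y),
\]
and the lemma follows from Proposition \ref{prop:key}.
\end{proof}

\section{Complete the proof}\label{sec6}
We first prove Theorem \ref{main-thm}. Note that $E\gg Q^dL$ in every case. For each $\nu$, let $s^\pm_{\nu,j}$ be the coefficients given by Lemma \ref{lem:Selberg} for the value of $J$ attached to $\nu$. Since $\psi_\nu$ and $w$ are non-negative, \eqref{eq:partition} gives
\begin{equation}\label{eq:sandwich}
\sum_\nu\sum_{|j|\leq J}s^-_{\nu,j}B_\nu(j)\leq N(Q,\delta)\leq\sum_\nu\sum_{|j|\leq J}s^+_{\nu,j}B_\nu(j).
\end{equation}

Consider the terms with $j=0$. We have $B_\nu(0)\ll HQ^d$, and so
\[
s^\pm_{\nu,0}B_\nu(0)=2\delta B_\nu(0)+O(R^{-1/4}Q^dL).
\]
Moreover,
\[
\sum_\nu B_\nu(0)=\sum_{q\leq Q}\sum_{a\in\Z^d}w\left(\frac aq\right)=\frac{Q^n}n\int_{\R^d}w(x)\,dx+O(Q^d).
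\]
These terms therefore contribute $N_0(Q,\delta)+O(E)$ to each side of \eqref{eq:sandwich}.

Now fix $\nu$ and put $\eta=\delta+1/J$, so that $\eta Q=\delta Q+LR^{3/4}$. We have $B_\nu(-j)=\overline{B_\nu(j)}$. By Lemmas \ref{lem:Selberg} and \ref{lem:off}, the terms with $j\neq0$ contribute $O(E_1+E_2)$, where
\begin{align*}
E_1&:=R^{-1/2}Q^{d/2+1}\sum_Y\min\left(\eta,\frac1Y\right)Y^{d/2}\ell(Y),\\
E_2&:=R^{-1}Q^d\sum_Y\min\left(\eta,\frac1Y\right)(QY)^{2-r/2},
\end{align*}
and $Y$ runs over the powers of two in $[1,2J]$. If $d\geq3$, then
\[
E_1\ll R^{-1/2}Q^{d/2+1}J^{d/2-1}\leq R^{-1/2}Q^d.
\]
If $d=2$, then
\[
E_1\ll R^{-1/2}Q^2L\log(2+\eta J)\ll R^{-1/2}Q^2L\log\left(2+\frac{\delta Q}L\right).
\]
If $d=1$, then $1+\delta Q\leq\eta Q\leq R^{3/4}(1+\delta Q)$, and hence
\[
E_1\ll R^{-1/2}Q^{3/2}\eta^{1/2}\log\left(2+\frac1\eta\right)\ll R^{-1/8}Q(1+\delta Q)^{1/2}\log\frac{2Q}{1+\delta Q}.
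\]
Thus $E_1\ll R^{-1/8}E$ in all cases. If $r=4$, then $E_2\ll R^{-1}Q^d$. If $r=3$, then
\[
E_2\ll R^{-1}Q^d(\eta Q)^{1/2}\ll R^{-1/2}\left(\delta^{1/2}Q^{n-1/2}+Q^dL\right).
\]
Since $\sum_\nu2^{-|\nu|/8}$ converges, summing over $\nu$ proves Theorem \ref{main-thm}. \qed

\medskip

Corollary \ref{cor-upper} follows from the theorem. Indeed, $\delta^{1/2}Q^{n-1/2}$ is the geometric mean of $\delta Q^n$ and $Q^{n-1}$, while $\log(2+x)$ is $O(1+x)$ for $x\geq0$ and $o(x)$ as $x\to\infty$.

\begin{proof}[Proof of Proposition \ref{prop-sharp}]
(1) Here $qf(a/q)=f(a)/q$, so $\|qf(a/q)\|$ is either $0$ or at least $1/Q$. Hence $N(Q,\delta)$ takes the same value at $\delta=1/(4Q)$ and $\delta=1/(2Q)$, whereas the two values of $N_0(Q,\delta)$ differ by $\gg Q^{n-1}$.

For the other two parts, recall that a fixed interval contains $\gg\varphi(v)$ reduced fractions $b/v$ once $v$ exceeds a constant $v_0$. Here $\varphi$ is Euler's function.

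(2) Let $w\gg1$ on a box $I_1\times I_2$. Take $v_0<v\leq Q^{1/3}$, a reduced fraction $b/v\in I_1$, an integer $u$ with $Q/(2v)<u\leq Q/v$, and an integer $c$ with $c/u\in I_2$. Put $q=uv$ and $a=(bu,cv)$. Then $qf(a/q)=bc\in\Z$, and $(q,a)$ determines $b,v,u,c$. Therefore
\[
N(Q,\delta)\gg\sum_{v_0<v\leq Q^{1/3}}\varphi(v)\frac{Q^2}{v^2}\gg Q^2\log Q.
\]

(3) Let $w\gg1$ on a neighbourhood of a closed interval $I$. Take $v_0<v\leq Q^{1/3}$, a reduced fraction $b/v\in I$, and an integer $k$ with $k^2\leq\delta Q/2$. There are $\gg Q/v^2$ pairs of integers $(u,c)$ with $cv-bu=k$ and $Q/(4v)<u\leq Q/(2v)$. Put $q=2uv$ and $a=bu+cv$. Then
\[
\frac aq=\frac bv+\frac kq,\qquad qf\left(\frac aq\right)=2bc+\frac{k^2}q,\qquad 0\leq\frac{k^2}q\leq\delta.
\]
As $k/q\ll Q^{-1/2}$, we have $w(a/q)\gg1$. The pair $(q,a)$ determines $k^2$, and $(q,a,k)$ determines $b,v,u,c$. So each pair $(q,a)$ arises at most twice, and
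\[
N(Q,\delta)\gg(1+\delta Q)^{1/2}\sum_{v_0<v\leq Q^{1/3}}\varphi(v)\frac Q{v^2}\gg(1+\delta Q)^{1/2}Q\log Q.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-RS}]
Constants here may depend on $\alpha$. For given $m_1,m_2,m_3$ there are $O(1+\Delta M)$ choices of $m_4$. We may therefore assume that $\Delta M$ is smaller than a suitable constant. On the connected open set $U=\{x_1,x_2>0:\ x_1^\alpha+x_2^\alpha>1\}$, let
\[
f(x_1,x_2):=(x_1^\alpha+x_2^\alpha-1)^{1/\alpha}.
\]
A direct calculation gives
\[
\det\nabla^2f=-(\alpha-1)^2(x_1x_2)^{\alpha-2}f^{2-3\alpha}<0.
\]
For a solution $(m_1,\dots,m_4)$, the point $x=(m_1/m_3,m_2/m_3)$ lies in $[1/2,2]^2$ and satisfies
\[
x_1^\alpha+x_2^\alpha-1=(m_4/m_3)^\alpha+O(\Delta).
\]
Hence $x$ lies in a fixed compact subset of $U$, and $|m_3f(x)-m_4|\leq C\Delta M<1/2$ for some constant $C$. In particular, $m_4$ is determined by $m_1,m_2,m_3$. Choose $w\geq1$ on this compact set. By Corollary \ref{cor-upper}, the number of solutions is at most
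\[
N(2M,C\Delta M)\ll\Delta M^4+M^2\log M.\qedhere
\]
\end{proof}

\end{document}
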